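\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\title{Isometric immersions of hyperbolic $n$-space in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

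\maketitle

\begin{abstract}
Hyperbolic space $H^n$ has no isometric immersion in $\R^{2n-2}$, even locally, while the classical global constructions need $\R^{4n-3}$.
We show that $H^n$ has a smooth isometric immersion in $\R^{2n}$ for every $n\ge2$.
The image can be put in an arbitrarily small ball and the map descends to the cusp $H^n/\mathbb{Z}^{n-1}$; with either requirement, the dimension $2n$ is optimal.
The main tool is a product construction in which every horospherical direction is rolled up into a small circle, and a single extra plane is used to shrink these circles one at a time.
The shrinking takes place in $\R^4$. It is guided by an explicit path of flat cylinders, built with quaternionic multiplication, and it is made exact by the Nash--Moser theorem.
The same proof immerses in $\R^{2n}$ every metric $dt^2+\sum_{\alpha=1}^{n-1}G_\alpha(t)^2dx_\alpha^2$.
\end{abstract}

\section{Introduction}

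In what follows all maps are $C^\infty$, $\bS^1=\R/2\pi\mathbb{Z}$, $\bT^m=(\bS^1)^m$ and $n=m+1\ge2$.
Given positive functions $G_1,\dots,G_m$ on $\R$, we consider on $\R\times\bT^m$ the metric
\begin{equation}\label{eq:metric}
  g=dt^2+\sum_{\alpha=1}^{m}G_\alpha(t)^2\,dx_\alpha^2 .
\end{equation}
When all the $G_\alpha$ equal $e^t$, this is a complete hyperbolic manifold, which we denote by $H^n/\mathbb{Z}^{n-1}$. Its universal cover is the hyperbolic space $H^n$.

The problem of finding the least $q$ such that $H^n$ immerses isometrically in $\R^q$ goes back to Hilbert~\cite{Hi01}, who excluded $q=3$ for the hyperbolic plane.
Cartan~\cite{Ca19} proved that $q\ge2n-1$ even for small open sets of $H^n$. It is a long-standing conjecture that $q=2n-1$ is impossible for the whole space (see~\cite{Mo72} and the survey~\cite{Bo01}).
On the side of existence, Blanu\v{s}a~\cite{Bl55} embedded $H^n$ in $\R^{6n-5}$ and Rozendorn~\cite{Ro60} immersed $H^2$ in $\R^5$.
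The best bound for general $n$ that we know of is the following.

\begin{thmX}[Henke, 1981~\cite{He81}]\label{thm:henke}
$H^n$ has a smooth isometric immersion in $\R^{4n-3}$.
\end{thmX}

Constructions of this kind were extended to multiply warped products in~\cite{MV15}.
A recent preprint~\cite{OA26} immerses every closed Riemannian surface in $\R^4$. Neither that result nor Theorem~\ref{thm:henke} is used below.

We prove that every metric~\eqref{eq:metric} has an isometric immersion in an arbitrarily small ball of $\R^{2n}$ (Theorem~\ref{thm:main}).
This replaces $4n-3$ by $2n$ in Theorem~\ref{thm:henke}, which is within one of Cartan's local bound.
It also determines the least dimension exactly for $H^n/\mathbb{Z}^{n-1}$ and for bounded immersions of $H^n$ (Corollary~\ref{cor:hyp}).
We do not decide whether $H^n$, $n\ge3$, has an unbounded immersion in $\R^{2n-1}$.

The plan comes from De Leo's construction of free maps on tori in critical dimension~\cite{DL26}.
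There, a product lemma and an induction reduce all dimensions to a few low-dimensional blocks. The blocks are made by multiplying quaternions, starting from Hopf lifts of loops and from the two commuting circle actions $z\mapsto e^{xi}z$ and $z\mapsto ze^{yi}$ on $\HH$.
We use the same ingredients to build one block in $\R^4$, which divides by three the radius of a rolled-up direction.
The idea of passing to circles of higher and higher frequency is due to Blanu\v{s}a and Rozendorn.
The flat surfaces in $\bS^3$ that appear in the block are those of Bianchi and Pinkall~\cite{Bi96,Pi85}, and our treatment of the linearized equation starts from Nash's~\cite{Na56}.

\section{Isometric immersions of warped tori}

\paragraph{Combining circles.}
The term $G(t)^2dx^2$ is induced by the circle $\nu^{-1}G(t)e^{i\nu x}$, at the price of an additional term $\nu^{-2}G'(t)^2dt^2$.
When $G'$ is unbounded, no fixed frequency $\nu$ keeps this term below $dt^2$. We therefore need a way to raise $\nu$, and we first describe it for surfaces.

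Let $Z=\R\times\bS^1$, with coordinates $(s,x)$ and metric $ds^2+dx^2$. For a positive function $R=R(s)$ put
\[
  g_R=ds^2+R(s)^2dx^2 .
\]

\begin{definition}
Let $F\colon Z\to\R^4$ be an isometric immersion with constant norm $|F|=r$, and assume that $r|R'|<1$.
A {\bf cone over $F$} with profile $R$ is a map
\[
  (s,x)\longmapsto R(s)\,A\,F\bigl(\sigma(s),x+c\bigr),\qquad
  \sigma'=\frac{\sqrt{1-r^2R'^2}}{R},
\]
where $A\in O_4$, $c\in\R$ and $\sigma$ is any primitive of the function on the right.
\end{definition}

Since $\langle F,dF\rangle=0$, a cone induces the metric $(r^2R'^2+R^2\sigma'^2)\,ds^2+R^2dx^2=g_R$.

\begin{example}\label{ex:clifford}
For integers $(p,q)\ne(0,0)$, the Clifford cylinder
\[
  K_{p,q}(s,x)=\frac{1}{\sqrt{p^2+q^2}}\bigl(e^{i(px-qs)},\,e^{i(qx+ps)}\bigr)\in\C^2
\]
is an isometric immersion of $Z$ with constant norm.
Up to the action of $O_4$, a cone over $K_{p,0}$, $p>0$, is the map $p^{-1}R(s)\bigl(e^{ipx},e^{ip\sigma(s)}\bigr)$.
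Its second component does not depend on $x$.
\end{example}

We say that a map defined on $[t_0,t_1]\times\bT^k$ {\bf starts as} (resp.\ {\bf ends as}) another map if the two have the same derivatives of all orders along $\{t_0\}\times\bT^k$ (resp.\ $\{t_1\}\times\bT^k$).

\begin{definition}
A {\bf tripler} for $R\colon[0,\ell]\to(0,\infty)$ is an isometric immersion
\[
  \phi\colon\bigl([0,\ell]\times\bS^1,\,g_R\bigr)\longrightarrow\R^4,\qquad |\phi|<2,
\]
that starts as a cone over $K_{2,0}$ and ends as a cone over $K_{6,0}$, both with profile $R$.
\end{definition}

The next statement is proved in Section~\ref{sec:triplers}. In the present section we deduce the main theorem from it.

\begin{proposition}\label{prop:tripler}
There are positive integers $\ell,d$ and a number $\varepsilon>0$ such that every function $R$ on $[0,\ell]$ with $\|R-1\|_{C^d}<\varepsilon$ has a tripler.
\end{proposition}

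Fix a metric~\eqref{eq:metric}.
Let $\nu_1,\dots,\nu_m$ be positive integers, set $\rho_\alpha=G_\alpha/\nu_\alpha$, and let $B=B(t)$ be a positive function.
On any interval where $\sum\rho_\alpha'^2+B'^2<1$, we call {\bf standard}, with frequencies $\nu_\alpha$ and radius $B$, the maps
\begin{equation}\label{eq:standard}
  A\bigl(\rho_1e^{i\nu_1x_1},\dots,\rho_me^{i\nu_mx_m},\,Be^{i\psi(t)}\bigr)\in\C^n,
  \qquad
  \psi'=\frac{\sqrt{1-\sum\rho_\alpha'^2-B'^2}}{B},
\end{equation}
where $A\in O_{2n}$. They are isometric immersions for $g$.

Two standard maps with the same frequencies and radius differ by an element of $O_{2n}$.
Suppose that an immersion ends as a standard map at $t_1$ and that a second one starts at $t_1$ as a standard map with the same data. After composing the second with an orthogonal map, the two fit together smoothly.
We use this without further comment. It does not change the norm of either map.

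\begin{lemma}[Product lemma]\label{lem:product}
Let $J$ be a compact interval. There is a constant $C$ such that the following holds for all large enough even integers $\nu$.
Let $\nu_1,\dots,\nu_m\in\{\nu,3\nu\}$, let $\alpha$ be an index with $\nu_\alpha=\nu$ and let $t_0\in J$.
Then there are $t_1\in(t_0,t_0+C/\nu]$ and an isometric immersion $f\colon[t_0,t_1]\times\bT^m\to\R^{2n}$ with $|f|\le C/\nu$ such that
\begin{enumerate}
\item $f$ starts as a standard map with frequencies $\nu_1,\dots,\nu_m$ and radius $G_\alpha/\nu$;
\item $f$ ends as a standard map with $\nu_\alpha$ replaced by $3\nu$, the other frequencies unchanged, and radius $G_\alpha/(3\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All estimates are taken on the $1$-neighbourhood of $J$. Put
\[
  \lambda=\frac{2G_\alpha(t_0)}{\nu},\qquad
  s(t)=\frac1\lambda\int_{t_0}^{t}\Bigl(1-\sum_{\beta\ne\alpha}\rho_\beta'^2\Bigr)^{1/2} .
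\]
For large $\nu$ the integrand lies in $[\frac12,1]$, and each of its derivatives is bounded independently of $\nu$.
Hence $s(t)$ reaches the value $\ell$ at some $t_1\le t_0+2\ell\lambda$, and the derivatives of order $1,\dots,d$ of the inverse function $t(s)$ are $O(1/\nu)$.
Therefore
\[
  R(s)=\frac{G_\alpha(t(s))}{G_\alpha(t_0)},\qquad s\in[0,\ell],
\]
satisfies $\|R-1\|_{C^d}=O(1/\nu)$. For large $\nu$ it has a tripler $\phi$, by Proposition~\ref{prop:tripler}. Set
\[
  f(t,x)=\Bigl(\bigl(\rho_\beta(t)e^{i\nu_\beta x_\beta}\bigr)_{\beta\ne\alpha},\;
  \lambda\,\phi\bigl(s(t),\tfrac{\nu}{2}x_\alpha\bigr)\Bigr)\in\C^{m-1}\times\R^4=\R^{2n}.
\]
The two groups of components induce, respectively,
\[
  \sum_{\beta\ne\alpha}\bigl(\rho_\beta'^2dt^2+G_\beta^2dx_\beta^2\bigr)
  \qquad\text{and}\qquad
  \Bigl(1-\sum_{\beta\ne\alpha}\rho_\beta'^2\Bigr)dt^2+G_\alpha^2dx_\alpha^2 .
\]
So $f$ is isometric, and clearly $|f|=O(1/\nu)$.

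We have $\lambda R=2G_\alpha/\nu$. By Example~\ref{ex:clifford}, up to $O_4$ the last group starts as $\frac{G_\alpha}{\nu}(e^{i\nu x_\alpha},e^{i\psi})$ and ends as $\frac{G_\alpha}{3\nu}(e^{3i\nu x_\alpha},e^{i\tilde\psi})$, where $\psi,\tilde\psi$ are functions of $t$ with positive derivative.
These derivatives are as in~\eqref{eq:standard}, because cones are isometric.
\end{proof}

Denote by $S_\nu$ any standard map whose frequencies all equal $\nu$ and whose radius is the constant $1/\nu$.
On a given compact interval, $S_\nu$ is defined for all large $\nu$, and $|S_\nu|=O(1/\nu)$.

\begin{lemma}[Iteration]\label{lem:round}
Let $J$ be a compact interval. There is a constant $C$ such that, for all large enough even $\nu$ and all $t_0\in J$, there are $t_1\in(t_0,t_0+C/\nu]$ and an isometric immersion of $[t_0,t_1]\times\bT^m$ in the ball of radius $C/\nu$ of $\R^{2n}$ that starts as $S_\nu$ and ends as $S_{3\nu}$.
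\end{lemma}

\begin{proof}
We work in the $1$-neighbourhood $J'$ of $J$.
Fix a nondecreasing function $\chi\colon[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$.

We first show that the radius can be changed in time $O(1/\nu)$.
Let $B_0,B_1$ be any two of the functions $1/\nu$, $1/(3\nu)$, $G_\alpha/\nu$, $G_\alpha/(3\nu)$. On $J'$, they and their first derivatives are bounded by $C_1/\nu$, with $C_1$ independent of $\nu$.
On an interval $[t_*,t_*+D/\nu]\subset J'$ put
\[
  B=B_0+\chi\bigl(\nu(t-t_*)/D\bigr)\,(B_1-B_0).
\]
Then $|B'|\le C_1/\nu+C_1\max\chi'/D$. This is at most $\frac12$ if $D=4C_1\max\chi'$ and $\nu$ is large.
For large $\nu$ and frequencies in $\{\nu,3\nu\}$ we also have $\sum\rho_\alpha'^2\le\frac14$. So there is a standard map with radius $B$, and it passes from radius $B_0$ to radius $B_1$.

Now start from $S_\nu$. For $\alpha=1,\dots,m$ in turn, change the radius to $G_\alpha/\nu$ and apply Lemma~\ref{lem:product}, for the interval $J'$, to the index $\alpha$. Finally change the radius to $1/(3\nu)$.
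These $2m+1$ steps have total length $O(1/\nu)$, so they stay in $J'$ for large $\nu$, and each has norm $O(1/\nu)$.
\end{proof}

\begin{remark}
The constructions of Rozendorn and Henke reserve two planes for each direction $x_\alpha$ and one line for $t$, which gives $4m+1=4n-3$.
Here each direction has one plane, and a single further plane carries $t$ and serves all the directions in turn. This gives $2m+2=2n$.
\end{remark}

\begin{theorem}\label{thm:main}
For every $n\ge2$, every metric~\eqref{eq:metric} and every $\delta>0$, there is a smooth isometric immersion $f\colon(\R\times\bT^{n-1},g)\to\R^{2n}$ with $|f|<\delta$.
\end{theorem}

\begin{proof}
For each integer $p\ge0$, let $C_p$ be the constant of Lemma~\ref{lem:round} for $J=[p,p+1]$.
Choose $N_p$ so large that $C_p/N_p<\min(\delta,\frac12)$ and that, for all even $\nu\ge N_p$, the lemma applies and $S_\nu$ is defined over $[p,p+1]$ with norm less than $\delta$.

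Begin at $t=0$ with the jet of $S_\nu$ for any even $\nu\ge N_0$.
Suppose that $f$ has been built up to $t=p$ and ends there as $S_\nu$, with $\nu\ge N_p$ even.
Apply Lemma~\ref{lem:round} successively to $\nu,3\nu,9\nu,\dots$, until the frequency reaches a value $\nu'\ge N_{p+1}$.
However many steps this takes, their total length is less than
\[
  \frac{C_p}{\nu}\Bigl(1+\frac13+\frac19+\cdots\Bigr)<\frac34 .
\]
Continue with $S_{\nu'}$ up to $t=p+1$.
By induction we get an isometric immersion of $[0,\infty)\times\bT^m$ with norm less than $\delta$.

Do the same for the functions $G_\alpha(-t)$, using an initial frequency that is large enough for both problems.
Under $t\mapsto-t$, a standard map for the functions $G_\alpha(-t)$ becomes a standard map for the $G_\alpha(t)$, as one sees by conjugating the last complex coordinate.
Hence the two halves fit together smoothly at $t=0$.
\end{proof}

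\begin{corollary}\label{cor:hyp}
For every $n\ge2$, the space $H^n$ has a smooth isometric immersion in $\R^{2n}$. Moreover, $2n$ is the least $q$ such that
\begin{enumerate}
\item $H^n$ has an isometric immersion in $\R^q$ with bounded image;
\item $H^n/\mathbb{Z}^{n-1}$ has an isometric immersion in $\R^q$.
\end{enumerate}
\end{corollary}

\begin{proof}
For existence, take $G_\alpha=e^t$ in Theorem~\ref{thm:main} and compose with the covering map.
The lower bounds are known.
By Jorge and Koutroufiotis~\cite{JK81}, if a complete $n$-manifold with scalar curvature bounded below is isometrically immersed in a ball of radius $\rho$ of $\R^{2n-1}$, then the supremum of its sectional curvatures is at least $\rho^{-2}$. This gives (1).
By Nikolayevsky~\cite{Ni98}, a complete hyperbolic $n$-manifold that is not simply connected has no isometric immersion in $\R^{2n-1}$. This gives (2).
\end{proof}

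\section{Triplers exist}\label{sec:triplers}

We join $K_{2,0}$ to $K_{6,0}$ by an explicit path of flat cylinders lying in spheres.
Then we show that the cones over two nearby cylinders of the path can be glued isometrically.

\subsection*{Quaternionic preliminaries}

We identify $\R^4=\C^2$ with $\HH$ by $(z_1,z_2)\mapsto z_1+z_2j$. Left and right multiplications by unit quaternions are orthogonal maps.
A curve $\gamma$ in the unit sphere $\bS^3\subset\HH$ is \emph{horizontal} if $\gamma'\perp i\gamma$, that is, if $\gamma'\bar\gamma\perp i$.

Let $\gamma=\gamma(v)$ be horizontal with unit speed. Then $\gamma,i\gamma,\gamma',i\gamma'$ is an orthonormal basis of $\HH$.
Differentiating $\langle\gamma',\gamma\rangle=0$, $\langle\gamma',i\gamma\rangle=0$ and $|\gamma'|^2=1$, we find a function $\kappa$ such that
\begin{equation}\label{eq:frenet}
  \gamma''=-\gamma+\kappa\,i\gamma' .
\end{equation}

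\begin{definition}
A {\bf Hopf cylinder} of radius $r$ is a map $F\colon Z\to\HH$ whose lift to $\R^2$ has the form
\[
  F=r\,A\bigl(e^{iu}\gamma(v)\bigr).
\]
Here $A\in O_4$, the curve $\gamma\colon\R\to\bS^3$ is horizontal with unit speed, and $u,v$ are linear functions of $(s,x)$ with $r^2(du^2+dv^2)=ds^2+dx^2$ and $\partial v/\partial x\ne0$.
\end{definition}

\begin{lemma}\label{lem:hopf}
Let $F$ be a Hopf cylinder of radius $r$.
\begin{enumerate}
\item $F$ is an isometric immersion of $Z$ and $|F|=r$.
\item The vectors $F_u,F_v,F_{uu},F_{uv}$ form a basis of $\R^4$ at every point, and
\[
  F_{uu}+\kappa F_{uv}-F_{vv}=0 .
\]
\item Any two cones over $F$ with the same profile differ by an element of $O_4$ and a translation of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $A$ is the identity.
The vectors $F_u,F_v,F_{uu},F_{uv}$ are obtained by multiplying $i\gamma,\gamma',-\gamma,i\gamma'$ on the left by $re^{iu}$.
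Together with~\eqref{eq:frenet}, this proves (1) and (2).

Translating $u$ has the same effect as composing $F$ with an orthogonal map.
Since $\partial v/\partial x\ne0$, every translation of $Z$ is a translation of $u$ followed by a translation of $x$.
In particular this holds for the translation produced by changing the primitive $\sigma$, and (3) follows.
\end{proof}

\subsection*{An explicit path of Hopf cylinders}

Let $P\colon\bS^1\to\bS^3$ be a loop. Write $P'\bar P=\eta\,i+\mu$, with $\eta$ real and $\mu\in\operatorname{span}\{j,k\}$, and assume that $|\mu|\ge1$ everywhere. Put
\[
  U(y)=\int_0^y\eta,\qquad V(y)=\int_0^y|\mu|,\qquad
  a=\frac{U(2\pi)}{2\pi},\qquad b=\frac{V(2\pi)}{2\pi}\ge1 .
\]
As $V$ is a diffeomorphism of $\R$, we can define $\gamma$ by $\gamma(V(y))=e^{-iU(y)}P(y)$. Then
\[
  \gamma'\bar\gamma=e^{-iU}\frac{\mu}{|\mu|}\,e^{iU},\qquad
  \gamma(v+2\pi b)=e^{-2\pi ia}\gamma(v).
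\]
The first identity shows that $\gamma$ is horizontal with unit speed. The second shows that
\begin{equation}\label{eq:FP}
  F_P(s,x)=\frac{1}{\sqrt{a^2+b^2}}\;e^{i(ax+bs)}\,\gamma(bx-as)
\end{equation}
is $2\pi$-periodic in $x$.
Thus $F_P$ is a Hopf cylinder of radius at most $1$, and a smooth family of loops gives a smooth family of cylinders.

Let $w_0=(1+j)/\sqrt2$, so that $w_0\,i\,\bar w_0=-k$.
For integers $a$ and $b\ge1$, the loop $P(y)=e^{iay}w_0e^{iby}$ has $\eta=a$, $|\mu|=b$ and $\gamma(v)=w_0e^{iv}$.
Since $e^{iu}w_0e^{iv}=(e^{i(u+v)}+e^{i(u-v)}j)/\sqrt2$, formula~\eqref{eq:FP} gives
\begin{equation}\label{eq:ends}
  F_P=K_{a+b,\,a-b}\qquad\text{for}\qquad P(y)=e^{iay}w_0e^{iby}.
\end{equation}
We change $b$ by the belt trick, that is, by multiplying by a one-parameter group whose axis turns from $-i$ to $i$.

\begin{lemma}\label{lem:path}
There are two smooth families $F_\tau$ and $\tilde F_\tau$, $\tau\in\R$, of Hopf cylinders of radius at most $1$ such that
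\[
  F_0=K_{2,0},\qquad F_\pi=\tilde F_0=K_{4,-2},\qquad \tilde F_\pi=K_{6,0}.
\]
\end{lemma}

\begin{proof}
Let $\omega_\tau=-i\cos\tau+j\sin\tau$. For an integer $a$ consider the loops
\[
  P_{a,\tau}(y)=e^{iay}\,w_0\,e^{2iy}\,e^{\omega_\tau y}.
\]
We have
\[
  P_{a,\tau}'\bar P_{a,\tau}
  =ai-2e^{iay}ke^{-iay}+\bigl(e^{iay}w_0e^{2iy}\bigr)\,\omega_\tau\,\bigl(e^{iay}w_0e^{2iy}\bigr)^{-1}.
\]
The second term lies in $\operatorname{span}\{j,k\}$ and has norm $2$, while the third has norm $1$.
Hence $|\mu|\ge1$, and~\eqref{eq:FP} defines a smooth family $F_{a,\tau}$ of Hopf cylinders.
Since $P_{a,0}=e^{iay}w_0e^{iy}$ and $P_{a,\pi}=e^{iay}w_0e^{3iy}$, we get from~\eqref{eq:ends}
\[
  F_{1,0}=K_{2,0},\qquad F_{1,\pi}=K_{4,-2},\qquad F_{3,0}=K_{4,2},\qquad F_{3,\pi}=K_{6,0}.
\]
Let $\iota(z_1,z_2)=(z_1,\bar z_2)$. The operation $F\mapsto\iota F(-s,x)$ preserves Hopf cylinders and sends $K_{p,q}$ to $K_{p,-q}$.
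So we can take $F_\tau=F_{1,\tau}$ and $\tilde F_\tau(s,x)=\iota F_{3,\tau}(-s,x)$.
\end{proof}

\subsection*{The linearized equation and its solution}

Let $N=[0,1]\times\bS^1$. Call a function or tensor on $N$ \emph{flat} if it vanishes to infinite order along $\partial N$.
Denote by $\cE$ the space of flat maps $N\to\R^4$ and by $\cS$ the space of flat symmetric $2$-tensors.

We use the language of~\cite[Part II]{Ha82}.
With the $C^k$ norms, the spaces $\cE$, $\cS$, $C^\infty(N)$ and $C^\infty([0,1])$ are tame Fr\'echet spaces.
Nonlinear differential operators and integration along coordinate segments are smooth tame maps, and so are their compositions.

For $f\colon N\to\R^4$, the linearization at $f$ of the induced metric is
\[
  (L_fw)_{ab}=\langle f_a,w_b\rangle+\langle f_b,w_a\rangle .
\]
Fix a nondecreasing function $\chi=\chi(s)$ equal to $0$ near $s=0$ and to $1$ near $s=1$.
If $F$ is an isometric immersion of $Z$ and $e$ is a constant vector field, then
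\begin{equation}\label{eq:beta}
  \beta_e:=L_F(\chi\,\partial_eF)=\chi'\,(ds\otimes e^\flat+e^\flat\otimes ds)\in\cS .
\end{equation}
A surface in $\R^4$ is never free, and $L_f\colon\cE\to\cS$ need not be onto. The next lemma shows that one additional scalar unknown is enough.

\begin{lemma}\label{lem:linear}
Let $F$ be a Hopf cylinder. There is a constant vector $e$ with the following property.
For $(f,\beta)$ in a neighbourhood of $(F|_N,\beta_e)$ in $C^\infty(N,\R^4)\times\cS$, and for every $h\in\cS$, the equation
\begin{equation}\label{eq:lin}
  L_fw+\zeta\,\beta=h
\end{equation}
has a solution $(w,\zeta)\in\cE\times\R$ that is linear in $h$ and is a smooth tame function of $(f,\beta,h)$.
\end{lemma}

\begin{proof}
{\bf 1. Reduction to one scalar equation.}
The linear coordinates $(u,v)$ of $F$ give constant vector fields $\partial_u,\partial_v$ on $N$.
For $f$ near $F$, the vectors $f_u,f_v,f_{uu},f_{uv}$ form a basis, by Lemma~\ref{lem:hopf}(2).
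Expanding $f_{vv}$ in this basis gives a unique relation
\begin{equation}\label{eq:relation}
  Q^{ab}f_{ab}=W^af_a,\qquad Q^{ab}=Q^{ba},\qquad Q^{vv}=-1,
\end{equation}
where repeated indices are summed. Its coefficients are smooth functions of the $2$-jet of $f$.
For $f=F$ we have
\begin{equation}\label{eq:Q}
  Q=\begin{pmatrix}1&\kappa/2\\ \kappa/2&-1\end{pmatrix}
\end{equation}
in the coordinates $(u,v)$. Hence $Q$ is invertible for $f$ near $F$.

Put $\tilde h=h-\zeta\beta$ and $\xi_a=\langle w,f_a\rangle$. Equation~\eqref{eq:lin} becomes
\begin{equation}\label{eq:nash}
  \partial_a\xi_b+\partial_b\xi_a-2\langle w,f_{ab}\rangle=\tilde h_{ab}.
\end{equation}
Given a flat $1$-form $\xi$, the two equations $\langle w,f_a\rangle=\xi_a$ and the $uu$ and $uv$ components of~\eqref{eq:nash} determine a unique $w\in\cE$.
Contract~\eqref{eq:nash} with $Q$ and use~\eqref{eq:relation}. Since $Q^{vv}\neq0$, the remaining component of~\eqref{eq:nash} holds if and only if
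\[
  2Q^{ab}\partial_a\xi_b-2W^a\xi_a=Q^{ab}\tilde h_{ab}.
\]
We take as new unknown the vector field $Y^a=2Q^{ab}\xi_b$, and define a $1$-form $\theta$ by
\[
  \theta_aQ^{ab}=-\partial_aQ^{ab}-W^b .
\]
In the coordinates $(s,x)$, the equation to be solved is then
\begin{equation}\label{eq:scalar}
  (\partial_s+\theta_s)Y^s+(\partial_x+\theta_x)Y^x=\varphi,\qquad
  \varphi=Q^{ab}h_{ab}-\zeta\,Q^{ab}\beta_{ab}.
\end{equation}

\medskip
{\bf 2. Integration.}
For a function $\psi$ on $N$ put
\[
  E(s,x)=\exp\int_0^x\theta_x(s,x')\,dx',\qquad
  (M\psi)(s)=\frac{\int_0^{2\pi}E\psi\,dx}{\int_0^{2\pi}E\,dx},\qquad
  T\psi=E^{-1}\int_0^xE\psi\,dx' .
\]
Then $(\partial_x+\theta_x)T\psi=\psi$.
If $M\psi=0$, then $T\psi$ vanishes both at $x=0$ and at $x=2\pi$. As it solves a linear ODE with periodic coefficients, it is periodic in $x$.
It is flat whenever $\psi$ is.

We look for a solution of~\eqref{eq:scalar} of the form
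\[
  Y^s=y(s),\qquad Y^x=T\bigl(\varphi-y'-\theta_sy\bigr).
\]
By the above, this is a solution on $N$ provided that $y'+(M\theta_s)\,y=M\varphi$. Accordingly we set
\[
  I(s)=\exp\int_0^sM\theta_s,\qquad y(s)=I(s)^{-1}\int_0^sI\,M\varphi .
\]
Since $\varphi$ is flat, $y$ vanishes to infinite order at $s=0$. It does so at $s=1$ as well if $\int_0^1I\,M\varphi=0$, that is, if
\begin{equation}\label{eq:zeta}
  \zeta\int_0^1I\,M(Q^{ab}\beta_{ab})\,ds=\int_0^1I\,M(Q^{ab}h_{ab})\,ds .
\end{equation}
In that case $Y$, $\xi$ and $w$ are all flat.

\medskip
{\bf 3. Choice of $e$.}
Let $f=F$ and $\beta=\beta_e$. By~\eqref{eq:beta}, the coefficient of $\zeta$ in~\eqref{eq:zeta} is
\[
  2\int_0^1\chi'\,I\,M\bigl(Q(ds,e^\flat)\bigr)\,ds=2m_0\,\bar Q(ds,e^\flat),\qquad m_0=\int_0^1\chi'I\,ds>0 .
\]
Here $\bar Q$ is the average of $Q$ with respect to a probability measure on $N$ that does not depend on $e$.
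This average has the form~\eqref{eq:Q}, with $\kappa$ replaced by a constant $\bar\kappa$. Its determinant is $-1-\bar\kappa^2/4\ne0$.
So we can choose $e$ with $\bar Q(ds,e^\flat)\ne0$.

The coefficient of $\zeta$ remains nonzero for $(f,\beta)$ near $(F,\beta_e)$, and there~\eqref{eq:zeta} defines $\zeta$.
The resulting $(w,\zeta)$ is linear in $h$.
It is obtained from $(f,\beta,h)$ by differential operators and integrations along coordinate segments, so it is a smooth tame function of these data.
\end{proof}

\subsection*{Gluing cones}

We use the Nash--Moser theorem in the following form.

\begin{thmX}[{Hamilton~\cite[Theorem III.1.1.3]{Ha82}}]\label{thm:NM}
Let $\mathcal{P}$ be a smooth tame map from an open subset $\cU$ of a tame Fr\'echet space to a tame Fr\'echet space.
If the derivatives of $\mathcal{P}$ have a smooth tame family of right inverses, then $\mathcal{P}$ is locally surjective. In particular, $\mathcal{P}(\cU)$ is open.
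\end{thmX}

\begin{lemma}\label{lem:glue}
Let $F_\tau$, $\tau\in\R$, be a smooth family of Hopf cylinders of radii $r_\tau\le1$, and let $\tau_0\in\R$.
There are $\varepsilon>0$ and an integer $d$ with the following property. If
\[
  |\tau-\tau_0|<\varepsilon,\qquad|\tau'-\tau_0|<\varepsilon,\qquad\|R-1\|_{C^d([0,1])}<\varepsilon,
\]
then there is an isometric immersion $f\colon(N,g_R)\to\R^4$, with $|f|<2$, that starts as a cone over $F_\tau$ and ends as a cone over $F_{\tau'}$, both with profile $R$.
\end{lemma}

\begin{proof}
Let $e$ be the vector given by Lemma~\ref{lem:linear} for $F=F_{\tau_0}$.
Write $\Lambda=(\tau,\tau',R)$, and let $\Lambda_0=(\tau_0,\tau_0,1)$. For $\Lambda$ near $\Lambda_0$ and $c\in\R$ put
\[
  \sigma_\tau(s)=\int_0^s\frac{\sqrt{1-r_\tau^2R'^2}}{R},
\]
\[
  f_{\Lambda,c}(s,x)=R(s)\Bigl[(1-\chi(s))\,F_\tau\bigl(\sigma_\tau(s),x\bigr)
  +\chi(s)\,F_{\tau'}\bigl((\sigma_{\tau'}(s),x)+ce\bigr)\Bigr].
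\]
This map is a cone over $F_\tau$ near $s=0$ and a cone over $F_{\tau'}$ near $s=1$. In particular it is isometric for $g_R$ near $\partial N$.
Hence, for $w\in\cE$ and $f=f_{\Lambda,c}+w$, the tensor
\[
  \Psi(\Lambda,c,w)=\langle df,df\rangle-g_R
\]
belongs to $\cS$. The map $\Psi$ is smooth tame.
Since $f_{\Lambda_0,0}=F$, at the point $(\Lambda_0,0,0)$ we have
\[
  \Psi=0,\qquad \partial_c\Psi=L_F(\chi\,\partial_eF)=\beta_e .
\]
Choose an open neighbourhood $\cU$ of this point on which $|f|<2$ and Lemma~\ref{lem:linear} applies to the pair $(f,\partial_c\Psi)$. Define
\[
  \mathcal{P}\colon\cU\longrightarrow\bigl(\R^2\times C^\infty([0,1])\bigr)\times\cS,\qquad
  \mathcal{P}(\Lambda,c,w)=\bigl(\Lambda,\Psi(\Lambda,c,w)\bigr).
\]
The equation $D\mathcal{P}(\dot\Lambda,\dot c,\dot w)=(\dot\Lambda,h)$ reads
\[
  L_f\dot w+\dot c\,\partial_c\Psi=h-\partial_\Lambda\Psi\cdot\dot\Lambda ,
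\]
and its right-hand side lies in $\cS$.
So Lemma~\ref{lem:linear} provides a smooth tame family of right inverses of $D\mathcal{P}$.

By Theorem~\ref{thm:NM}, the set $\mathcal{P}(\cU)$ contains $(\Lambda,0)$ for all $\Lambda$ in a neighbourhood of $\Lambda_0$.
For suitable $\varepsilon$ and $d$, this neighbourhood contains every $\Lambda$ allowed in the statement.
If $\mathcal{P}(\Lambda,c,w)=(\Lambda,0)$, then $f=f_{\Lambda,c}+w$ is isometric. It starts and ends as required because $w$ is flat.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tripler}]
Apply Lemma~\ref{lem:glue} at every $\tau_0\in[0,\pi]$, for both families of Lemma~\ref{lem:path}.
By compactness there are $\varepsilon>0$, an integer $d$ and a finite sequence of Hopf cylinders
\[
  K_{2,0}=F^{(0)},\;F^{(1)},\;\dots,\;F^{(\ell)}=K_{6,0}
\]
such that the conclusion of Lemma~\ref{lem:glue} holds for each pair $F^{(l-1)},F^{(l)}$ and for every profile that is $\varepsilon$-close to $1$ in $C^d([0,1])$.

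Let $R$ be a function on $[0,\ell]$ with $\|R-1\|_{C^d}<\varepsilon$.
For $l=1,\dots,\ell$ we get an isometric immersion $\phi_l$ of $([l-1,l]\times\bS^1,g_R)$, with $|\phi_l|<2$, that starts as a cone over $F^{(l-1)}$ and ends as a cone over $F^{(l)}$.
These properties are preserved when $\phi_l$ is composed with an element of $O_4$ and a translation of $x$.
By Lemma~\ref{lem:hopf}(3), we can adjust $\phi_2,\dots,\phi_\ell$ in this way, one after the other, so that $\phi_{l-1}$ and $\phi_l$ have the same derivatives of all orders along $s=l-1$.
Together they form a tripler for $R$.
\end{proof}

\end{document}
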